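\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\NM}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\rr}{\mathsf{r}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title{Borel summation of the Birkhoff-Gustavson normal form and instantons
for nearly resonant Schr\"odinger operators}
\author{Claude}
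\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Birkhoff-Gustavson normal form describes each cluster of low eigenvalues
of a semiclassical Schr\"odinger operator by a series which is in general
divergent. We study its Borel summation for polynomial wells, in any dimension
and uniformly near resonances. Let $S$ be the least action of a real
instanton. We prove that the Borel transform is analytic on $[0,S)$, and that
it yields the secular polynomial of the cluster up to $\OO(e^{-T/\hbar})$ for
every $T<S$. This threshold is optimal when the shortest instanton is unique
and transverse. When the inverted potential is non-trapping, the Borel sum is
exact. The last case includes the near Fermi resonance model of Bourebai,
Ghomari and V\~u Ng\d{o}c.
\end{abstract}

\section{Introduction and motivation}

This article deals with the low eigenvalues of the operator
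\begin{equation}
\hat P_\varepsilon(\hbar)=-\frac{\hbar^2}{2}\Delta+V_\varepsilon(x),
\qquad x\in\RM^n,
\end{equation}
and with the possibility of computing them \emph{exactly} by perturbation
theory. We call \emph{well} a real polynomial $V$ of degree $2m$ such that
$V(0)=0$, $V''(0)>0$, and both $V$ and its homogeneous part of degree $2m$ are
positive on $\RM^n\setminus0$. A well is comparable to $|x|^2+|x|^{2m}$, and
may have many critical points. Throughout, $V_\varepsilon$ is a family of
wells of the same degree, smooth in a small real parameter $\varepsilon$, and
$V_0''(0)=\operatorname{diag}(\omega_1^2,\dots,\omega_n^2)$. The frequencies
$\omega_j>0$ are arbitrary.

Fix a value $\nu$ of $\sum_j\omega_j(\alpha_j+\frac12)$, $\alpha\in\NM^n$, and
let $d$ be its multiplicity. Let $\CC$ be a circle centred at $\nu$ which
leaves all the other values outside. For small $\varepsilon$ and $\hbar$, the
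operator $\hbar^{-1}\hat P_\varepsilon$ has exactly $d$ eigenvalues
$\mu_1,\dots,\mu_d$ inside $\CC$ \cite{HS,Si}. They form a \emph{polyad},
which we encode by its secular polynomial
\begin{equation}\label{eq:D}
D(\mu;\varepsilon,\hbar)=\prod_{j=1}^d(\mu-\mu_j)\ \sim\
\sum_{k\ge0}D_k(\mu;\varepsilon)\,\hbar^k .
\end{equation}
For $d=1$ this amounts to the Rayleigh-Schr\"odinger series. When $\omega$ is
resonant and $\varepsilon$ is a detuning, the series of the individual $\mu_j$
contain small denominators, whereas the $D_k$ do not. The series \eqref{eq:D}
is computed by the quantum Birkhoff-Gustavson normal form \cite{Sj92,CV}, which
Bourebai, Ghomari and V\~u Ng\d{o}c \cite{BGV} have extended to near
resonances (see Remark~\ref{rem:BG}).

The limitation of the method is divergence. It occurs already for the quartic
oscillator \cite{BW}, and generically for the classical normal form \cite{Kr}.
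Analytic WKB constructions such as \cite{MS} lead, after optimal truncation, to
an error $\OO(e^{-c/\hbar})$ for some small $c$. To go further, one forms the
Borel transform
\begin{equation}\label{eq:B}
B(\mu;\varepsilon,s)=\sum_{k\ge0}D_k(\mu;\varepsilon)\frac{s^k}{k!}
\end{equation}
and asks whether it continues along $s>0$, and whether its Laplace transform
is $D$. Graffi, Grecchi and Simon \cite{GGS} proved Borel summability for
harmonic oscillators perturbed by a positive homogeneous polynomial, and
Hunziker and Pillet \cite{HP} dealt with degenerate levels. In one dimension,
general polynomials are accessible to the exact WKB method \cite{Vo,DDP},
which is based on ordinary differential equations.

For general wells in several dimensions, physics offers a prediction which
goes back to Lipatov \cite{Li}, Br\'ezin, Le Guillou and Zinn-Justin
\cite{BLZ}, and 't~Hooft \cite{tH}; see \cite{SSV} for a modern account. It is
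derived from path integrals, and says that the obstruction to Borel summation
comes from the real trajectories of finite action in the inverted potential.
To formulate it, put
\[
H=\tfrac12|\xi|^2+V,\qquad q=\tfrac12|\xi|^2-V,\qquad
\XX=\xi\cdot\partial_x+\nabla V\cdot\partial_\xi ,
\]
and let $\Phi^t$ be the flow of $\XX$, the Hamiltonian vector field of $q$. An
\emph{instanton} is a non-constant orbit which tends to the origin as
$t\to\pm\infty$. It lies in $\{q=0\}$, and its \emph{action} is
$\int H\,dt=\int\sqrt{2V}\,|dx|$. In other words, it is a geodesic loop of the
Agmon metric $2V\,dx^2$ based at the minimum. We denote by $S\in(0,+\infty]$
the infimum of the actions of the instantons of $V_0$.

Our purpose is to prove this prediction in a quantitative form. We are not
aware of an earlier proof for general wells in dimension $n\ge2$. The idea is
to let $z=1/\hbar$ go to infinity along a ray close to the imaginary axis.
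There the operator becomes a weakly damped Schr\"odinger operator with
potential $-V$. An eigenfunction is a wave radiated from the origin, damped by
$e^{-\ell\Re z}$ after it has travelled an Agmon length $\ell$, and the local
series can only miss the part of this wave that comes back. All other errors
are $\OO(e^{-c|z|})$. We do not know $c$, but near the imaginary axis such
errors are much smaller than $e^{-T\Re z}$.

The results are arranged as follows.

Section~\ref{sec:prep} extends $D$ to complex $\hbar$, and reduces Borel
summation to an estimate along one ray. In Section~\ref{sec:series} we obtain
Gevrey bounds on a polyad which are uniform in the detuning
(Theorem~\ref{th:gevrey}), and the corresponding quasimodes.

Section~\ref{sec:spectral} contains the three main theorems. For every well
and every $T<S$, the function $B$ is analytic along $[0,T]$ and
\begin{equation}\label{eq:main}
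D(\mu;\varepsilon,\hbar)=\frac1\hbar\int_0^Te^{-s/\hbar}
B(\mu;\varepsilon,s)\,ds+\OO(e^{-T/\hbar})
\end{equation}
(Theorem~\ref{th:A}). If the flow is non-trapping on $\{q=0\}$, one may take
$T=\infty$, with no remainder (Theorem~\ref{th:B}). If the shortest instanton
is unique and transverse, \eqref{eq:main} fails for the ground state as soon as
$T>S$ (Theorem~\ref{th:C}).

In Section~\ref{sec:ex} we show that the Borel sum is exact for the near Fermi
resonance studied in \cite{BGV}, and we construct planar wells for which it is
not.

\section{Preparation: complex values of $\hbar$}\label{sec:prep}

We write
\[
z=1/\hbar=e^{-i\theta}/h,\qquad h>0,\qquad \tau=\cos\theta=h\Re z .
\]
The parameter $\varepsilon$ will mostly be omitted, and estimates are uniform
for small $\varepsilon$. Statements about polynomials in $\mu$ are meant
coefficient by coefficient. We use the bilinear pairing $(u,v)=\int uv\,dx$.
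Consider
\[
L_\beta=-\frac{e^{-2i\beta}}{2z}\Delta+zV(e^{i\beta}x),\qquad
L=L_0=\hbar^{-1}\hat P ,
\]
for
\begin{equation}\label{eq:range}
|\theta-2\beta|<\pi/2,\qquad|\theta-2m\beta|<\pi/2 .
\end{equation}
The following facts are classical \cite[Chapters VII and IX]{Ka},
\cite[XIII.10]{RS}, \cite{NR}. The $L_\beta$ form a holomorphic family of
m-sectorial operators with compact resolvent, symmetric for $(\cdot,\cdot)$.
Their eigenvalues and multiplicities do not depend on $\beta$. They are
globally elliptic, so that the common domain of their powers is the Schwartz
space $\mathcal S$. Likewise, for $|\theta|<\pi/2$, the oscillator
\[
Q_\theta=-\tfrac12e^{i\theta}\Delta_y+\tfrac12e^{-i\theta}\,y\cdot V''(0)y
\]
has the same eigenvalues as $Q_0$, and its eigenfunctions are obtained from
those of $Q_0$ by the substitution $y\mapsto e^{-i\theta/2}y$. For small
$\varepsilon$, it has $d$ eigenvalues inside $\CC$ and none on $\CC$.

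\begin{lemm}\label{lem:sector}
Let $\theta_0<\pi/2$. In the variable $y=x/\sqrt h$, we have
$\|L^{-1}-Q_\theta^{-1}\|\to0$ as $h\to0$, uniformly for
$|\theta|\le\theta_0$. Hence, for $|z|$ large in this sector, the resolvent of
$L$ is bounded on $\CC$, its Riesz projector $\Pi$ has rank $d$, and
$D=\det(\mu-L|_{\operatorname{Ran}\Pi})$ is bounded and holomorphic in $z$.
\end{lemm}

\begin{proof}
Take a sequence $h\to0$ along which $\theta$ and $\varepsilon$ converge, and
let $A=L^{-1}-Q_\theta^{-1}$. Since $V\ge c|x|^2$, we have
$\Re\langle Lu,u\rangle\ge c(\|\nabla_yu\|^2+\|yu\|^2)$. So the operators $A$
map the unit ball into a fixed compact set. Since $(L-Q_\theta)u\to0$ for
$u\in\mathcal S$, they tend to $0$ strongly, and so do their adjoints. If
$\|u_h\|=1$ and $Au_h\to v$, then
$\|v\|^2=\lim\langle u_h,A^*v\rangle=0$. Thus $\|A\|\to0$.
\end{proof}

Sectors of opening less than $\pi$ are too narrow for Watson's theorem. We
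shall use instead a variant of the Cauchy-Heine argument of Ramis and Sibuya
(see \cite{LR}).

\begin{lemm}\label{lem:borel}
Let $B$ be holomorphic near the disc $|s|\le\sigma$, and put
$F_\pm(z)=\int_0^{\mp i\sigma}e^{-zs}B(s)\,ds$. Let $f$ be bounded and
holomorphic near $\{|\arg z|\le\theta_0,\ |z|\ge R\}$, where
$0<\theta_0<\pi/2$. Assume that
\[
f(z)-zF_\pm(z)=\OO(e^{-T_1\Re z})\quad\text{on the ray }\arg z=\pm\theta_0 .
\]
Then $B$ continues analytically along $[0,T_1)$ and, for $0<T<T_1$,
\[
f(z)=z\int_0^Te^{-zs}B(s)\,ds+\OO(e^{-Tz}),\qquad z\to+\infty .
\]
\end{lemm}

\begin{proof}
Let $F=f/z$, and let $\gamma_\pm$ be the two halves of the boundary of the
sector, going from $R$ to infinity. Define
\[
A(s)=\frac1{2\pi i}\sum_\pm\pm\int_{\gamma_\pm}(F-F_\pm)(\zeta)\,
e^{\zeta s}d\zeta,\qquad
C(s)=\frac1{2\pi i}\int_{-i\sigma}^{i\sigma}
\frac{B(s')e^{R(s-s')}}{s'-s}\,ds' .
\]
The function $A$ is holomorphic near $(-\infty,T_1)$. For $s<0$ the
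contribution of $F$ vanishes by Cauchy's theorem, while
\begin{equation}\label{eq:fubini}
\int_{\gamma_\pm}F_\pm(\zeta)e^{\zeta s}d\zeta
=\int_0^{\mp i\sigma}\frac{B(s')e^{R(s-s')}}{s'-s}\,ds' .
\end{equation}
So $A=C$ for $s<0$. The jump formula for Cauchy integrals then gives $B=A-C$
for small $s>0$, and this continues $B$ along $(0,T_1)$.

For large real $z$, integration in $s$ gives
\[
\int_0^Te^{-zs}A(s)\,ds=\frac1{2\pi i}\sum_\pm\pm\int_{\gamma_\pm}
\frac{(F-F_\pm)(\zeta)}{z-\zeta}\,d\zeta+\OO(e^{-Tz}/z).
\]
The contribution of $F$ is $F(z)$. Since $F_\pm=\OO(1/|\zeta|)$ for
$\pm\Im\zeta\ge0$, we may replace $\gamma_\pm$ by $R+e^{\pm3\pi i/4}\RM_+$ in
the other two terms. On these paths
$(z-\zeta)^{-1}=\int_0^\infty e^{(\zeta-z)s}ds$, and \eqref{eq:fubini} holds
for $s>0$. So the two terms add up to $\int_0^\infty e^{-zs}C(s)\,ds$. As
$C(s)=\OO(e^{Rs})$ for $s\ge T$, the lemma follows.
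\end{proof}

\section{The normal form series on a polyad}\label{sec:series}

\subsection{Gevrey estimates in near resonance}

The origin is a hyperbolic fixed point of $\XX$. Its local unstable and stable
manifolds are the graphs of $\nabla\varphi$ and $-\nabla\varphi$, where
$\varphi=\sum_{k\ge2}\varphi_k$ is analytic, $|\nabla\varphi|^2=2V$ and
$\varphi''(0)=V''(0)^{1/2}$ \cite{HS}. Here $\varphi_k$ is homogeneous of
degree $k$, and the series converges on a complex ball independent of
$\varepsilon$. Put $g=z^{-1/2}$ and $x=gy$. Then
\[
e^{z\varphi}Le^{-z\varphi}
=\nabla\varphi\cdot\nabla_x+\tfrac12\Delta\varphi-\tfrac1{2z}\Delta_x
=\sum_{k\ge0}g^k\LL_k=:\LL(g),
\]
where $\LL_k=\nabla\varphi_{k+2}(y)\cdot\nabla_y+\frac12\Delta\varphi_{k+2}(y)$,
with the additional term $-\frac12\Delta_y$ when $k=0$. The operator $\LL_k$
raises the degree of a polynomial by at most $k$. Let $N$ be the largest
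$|\alpha|$ such that $\sum\omega_j(\alpha_j+\frac12)=\nu$.

\begin{theo}\label{th:gevrey}
There are formal series $a=\sum g^ka_k(y)$ and $M=\sum g^kM_k$, where $a_k$ is
a row of $d$ real polynomials of degree at most $N+k$ and $M_k$ is a
$d\times d$ matrix, such that $\LL a=aM$. The row $a_0$ is a basis of the
spectral subspace of $\LL_0$ associated with $\CC$, and
\[
\|M_k\|\le C^{k+1}(k+1)^{k/2},\qquad
|a_k(y)|\le C^{k+1}\big(\sqrt{k+1}+|y|\big)^{N+k}\quad(y\in\CM^n).
\]
Moreover $\det(\mu-M)=\sum D_kg^{2k}$, with $|D_k|\le C^{k+1}k!$.
\end{theo}

\begin{proof}
Given $K$, equip the polynomials of degree at most $N+K$ with the norm
$\|\sum c_\alpha y^\alpha\|=\sum|c_\alpha|R^{|\alpha|}$, where
$R=A\sqrt{N+K+1}$. Let $\LL^K(g)$ be $\LL(g)$ followed by truncation at degree
$N+K$. The operator $\mathcal N=\sum\omega_j(y_j\partial_j+\frac12)$ is
diagonal on monomials. For $\mu\in\CC$ and $|g|R$ small,
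\[
\|(\mathcal N-\mu)^{-1}y^\alpha\|\le\frac{C\|y^\alpha\|}{1+|\alpha|},\qquad
\|(\LL^K-\mathcal N)y^\alpha\|\le
C\big(|\varepsilon|+A^{-2}+|g|R\big)(1+|\alpha|)\|y^\alpha\| ,
\]
with $C$ independent of $K$ and $A$. In this norm, operator bounds may be
checked on monomials. So if $A$ is a large constant, $\varepsilon$ is small and
$|g|\le c/R$, the Neumann series for the resolvent of $\LL^K$ converges on
$\CC$. The Riesz projector $\Pi^K(g)$ is then holomorphic, and within $\frac12$
of the projector $\Pi^0$ of $\mathcal N$.

Let $e$ be the row of the $d$ monomials spanning $\operatorname{Ran}\Pi^0$, and
$a^K=\Pi^Ke$. Then $\LL^Ka^K=a^KM^K$, where $M^K$ is the matrix in the basis
$e$ of $(\Pi^0\Pi^K\Pi^0)^{-1}\Pi^0\LL^K\Pi^K\Pi^0$. Both $a^K$ and $M^K$ are
$\OO(R^N)$. Since $(\LL_0-\mu)^{-1}$ does not raise degrees, the coefficient of
$g^k$ in $a^K$ has degree at most $N+k$. Hence the coefficients of order
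$k\le K$ of $a^K$ and $M^K$ are not affected by the truncation, and they define
$a_k$ and $M_k$. Cauchy's inequality with $K=k$ bounds their norms by
$CR^N(R/c)^k$. Together with
$|a_k(y)|\le\|a_k\|\max(1,|y|/R)^{N+k}$, this gives the estimates.

Finally, $\LL$ is invariant under $(y,g)\mapsto(-y,-g)$. So $M(-g)$ is
conjugate to $M(g)$, and the determinant is even in $g$. The bound on $D_k$
follows by expanding it.
\end{proof}

We use these $D_k$ to define the convergent series \eqref{eq:B}.
Theorem~\ref{th:A} will show that they are the coefficients in \eqref{eq:D}.

\begin{rema}\label{rem:BG}
Let $\hat H_{2,0}+\hat K_\varepsilon$ be the normal form of
\cite[Theorem~3.3]{BGV}. In the variable $y$, the conjugation which produces it
is a formal series in $(g,\varepsilon)$ starting with the identity. The same is
true of multiplication by $\exp(z\varphi-\frac12\sum\omega_jy_j^2)$. Such
conjugations intertwine the formal Riesz projectors. Therefore the Taylor
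series in $\varepsilon$ of $\sum D_k\hbar^k$ is the characteristic polynomial
of $\hbar^{-1}(\hat H_{2,0}+\hat K_\varepsilon)$ on
$\ker(\hat H_{2,0}-\hbar\nu)$. When $V_\varepsilon$ is analytic in
$\varepsilon$, so are the $D_k$, and the normal form determines them.
\end{rema}

\subsection{Quasimodes}

From now on $\theta\ge0$; negative values are reached by complex conjugation.
A quantity is called \emph{negligible} if it is $\OO(e^{-c/h})$ with $c>0$
\emph{independent of $\tau$}. We say that an estimate holds \emph{for small
$\tau$} if it holds as $h\to0$ for each fixed, sufficiently small $\tau>0$,
with a constant which may depend on $\tau$. Since
$e^{-T\Re z}=e^{-T\tau/h}$, a negligible quantity is $\OO(e^{-T\Re z})$ for
small $\tau$, whatever the given $T$.

Let $Z$ be an auxiliary parameter with $|z|/2\le Z\le2|z|$. All estimates will
be uniform in $Z$. Put
\[
a^Z(x)=\sum_{k\le\kappa Z}g^ka_k(x/g),\qquad M^Z=\sum_{k\le\kappa Z}g^kM_k .
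\]
We fix $\kappa$ and $r$ so small that, for complex $|x|\le3r$ and large $|z|$,
the terms of these sums are $\OO(4^{-k}(1+|x|/\sqrt h)^N)$ and $\OO(4^{-k})$,
and the coefficients of $g^k\LL_k$ in the variable $x$ are $\OO(4^{-k})$. In
$\LL a^Z-a^ZM^Z$ all products of total order at most $\kappa Z$ cancel, so this
difference is negligible for $|x|\le2r$.

For the same reason, $\det(\mu-M^Z)-\sum_{2k\le\kappa Z}D_kz^{-k}$ is
negligible. Choose $\sigma$ with $|D_k|\le Ck!(2\sigma)^{-k}$; we may assume
$\kappa\le\sigma/2$. Then
\begin{equation}\label{eq:trunc}
\det(\mu-M^Z)-z\int_0^{i\sigma}e^{-zs}B(s)\,ds
\quad\text{is negligible for }\tfrac\pi4\le\theta\le\tfrac\pi2 .
\end{equation}
Indeed, write $z^{-k}=z\int_0^{i\infty}e^{-zs}s^k\,ds/k!$. On $[0,i\sigma]$ the
tail $2k>\kappa Z$ of the series $B$ is negligible. On $[i\sigma,i\infty)$ we
use $|e^{-zs}|\le e^{-|zs|/\sqrt2}$, and $(|s|/2\sigma)^k\le e^{|zs|/4}$ for
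$2k\le\kappa Z$.

Ordinary cutoffs would destroy exponential localization in frequency. For
$b\in C_c^\infty(\{|x|<r/2\})$ we therefore use
$b_Z=b*(Z/\pi)^{n/2}e^{-Z|x|^2}$. It is an entire function, and
\begin{equation}\label{eq:bZ}
|b_Z(x+ix')|\le C\exp\big(Z|x'|^2-\tfrac Z2\operatorname{dist}(x,\supp b)^2\big).
\end{equation}
Fix $\chi_0\in C_c^\infty(\{|x|<r\})$ equal to $1$ for $|x|\le3r/4$.

\begin{defi}
A \emph{WKB state carried by} a compact set $K\subset\{|x|<r/2\}$ is a finite
sum of functions $\chi_0\,b_Z\,a\,e^{-z\varphi}$, where $\supp b\subset K$ and
$a$ is holomorphic and $\OO(h^{-C})$ for $|x|<2r$.
\end{defi}

Given $\chi\in C_c^\infty(\{|x|<r/2\})$ equal to $1$ near $0$, we define the
rows
\[
v=\chi_0\chi_Za^Ze^{-z\varphi},\qquad\rr=Lv-vM^Z,\qquad u=\Pi v .
\]
Up to a negligible term in $L^2$,
\begin{equation}\label{eq:r}
\rr=\chi_0\,e^{-z\varphi}\Big((\nabla\chi)_Z\cdot
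\big(a^Z\nabla\varphi-z^{-1}\nabla a^Z\big)-\tfrac1{2z}(\Delta\chi)_Z\,a^Z\Big),
\end{equation}
which is a row of WKB states carried by $\supp\nabla\chi$.

\begin{lemm}\label{lem:compare}
Fix $\theta<\pi/2$. For small $h$, the row $u$ is a basis of
$\operatorname{Ran}\Pi$, $\|u\|=\OO(1)$, and $Lu=u\mathcal M$ with a bounded
matrix $\mathcal M$. The matrix $\Gamma=((u_i,v_j))$ satisfies
$\Gamma^{-1}=\OO(h^{-n/2})$, and
\[
D=\det\big(\mu-M^Z-\Gamma^{-1}((u_i,\rr_j))\big).
\]
\end{lemm}

\begin{proof}
By dominated convergence, $v(\sqrt h\,\cdot)$ tends in $L^2$ to
$(a_0e^{-\varphi_2})(e^{-i\theta/2}\,\cdot)$, which is a basis of the spectral
subspace of $Q_\theta$. By Lemma~\ref{lem:sector}, $u(\sqrt h\,\cdot)$ has the
same limit, and $L\Pi$ is bounded. After rotating the contour, we see that
$h^{-n/2}\Gamma$ tends to $e^{in\theta/2}$ times the Gram matrix of the real
functions $a_0e^{-\varphi_2}$. Finally, $(Lu_i,v_j)=(u_i,Lv_j)$ reads
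${}^t\!\mathcal M\,\Gamma=\Gamma M^Z+((u_i,\rr_j))$.
\end{proof}

\section{Spectral analysis near the imaginary axis}\label{sec:spectral}

\subsection{Weighted estimates in the Bargmann representation}

We use exponential weights in phase space, following Sj\"ostrand and Martinez
(see \cite[Chapter~3]{Ma}). For polynomial symbols the method is elementary.

For $\rho=(x,\xi)$ let $w=(x-i\xi)/\sqrt2$, and put
\[
\TT u(\rho)=2^{-n/2}(\pi h)^{-3n/4}\int e^{-i\xi\cdot(y-x/2)/h-|y-x|^2/2h}
u(y)\,dy=e^{-|w|^2/2h}U(w).
\]
The map $\TT$ is an isometry into $L^2(\RM^{2n})$, and $U$ is entire. The
operators $(y_j-h\partial_j)/\sqrt2$ and $(y_j+h\partial_j)/\sqrt2$ act on $U$
as $w_j$ and $h\partial_{w_j}$. We also have
\begin{equation}\label{eq:pair}
|(u,v)|\le\int|\TT u(x,\xi)|\,|\TT v(x,-\xi)|\,dx\,d\xi .
\end{equation}

The operator $hL_\beta$ has symbol
$p=\frac12e^{i(\theta-2\beta)}|\xi|^2+e^{-i\theta}V(e^{i\beta}x)$, which we view
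as a polynomial in $(w,\bar w)$. For a real
$\psi\in C_c^\infty(\RM^{2n}\setminus0)$, put
$\|u\|_\psi=\|e^{\psi/h}\TT u\|$, and let $p_\psi$ be obtained from $p$ by
replacing $\bar w$ with $\bar w-2\partial_w\psi$. Suppose that $\psi=\lambda G$
with $G$ fixed, and that $\lambda,\tau,\beta$ are small. Since
$\Re(2i\partial_{\bar w}q\cdot\partial_wG)=\XX G$, Taylor's formula gives, on
all of $\RM^{2n}$,
\begin{equation}\label{eq:taylor}
\begin{aligned}
\Re p_\psi&=\tau H+\beta\,\XX(x\cdot\xi)-\lambda\,\XX G
+\OO(\lambda^2+\tau^2+\beta^2)H,\\
\Im p_\psi&=q+\OO(|\lambda|+|\tau|+|\beta|)H .
\end{aligned}
\end{equation}

\begin{lemm}\label{lem:energy}
Assume \eqref{eq:range}, and let $f-1\in C_c^\infty(\RM^{2n})$. For
$u\in\mathcal S$,
\begin{equation}\label{eq:energy}
\int f\,\TT(hL_\beta u)\,\overline{\TT u}\,e^{2\psi/h}
=\int\big(fp_\psi+\OO(h)(1+H)\big)|\TT u|^2e^{2\psi/h}.
\end{equation}
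Suppose moreover that $\Re(fp_\psi)\ge cH$ with $c>0$, and that $u$ is a row
with $L_\beta u=u\mathcal M$, $\mathcal M$ bounded. Then, for small $h$, at
least half of $\|u\|_\psi^2$ comes from a ball $|\rho|^2\le Ch$. In particular
$\|u\|_\psi^2\le2\|u\|^2$.
\end{lemm}

\begin{proof}
Write $hL_\beta$ as a combination of the monomials
$(h\partial_w)^\alpha w^{\alpha'}$. The same combination of the
$\bar w^\alpha w^{\alpha'}$ is the anti-Wick symbol, which equals
$p+\OO(h)(1+H)$. Now integrate by parts, using $\partial_w\bar U=0$. Each
$-h\partial_w$ falling on $e^{(2\psi-|w|^2)/h}$ produces
$\bar w-2\partial_w\psi$. The terms where it falls on $f$ or on a derivative of
$\psi$ are $\OO(h)$ and compactly supported. This proves \eqref{eq:energy}.

Taking real parts and summing over the row, we get
$\int H|\TT u|^2e^{2\psi/h}\le Ch\|u\|_\psi^2$ for small $h$. The last
assertions follow, because $H\ge c|\rho|^2$ and $\psi=0$ near $0$.
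\end{proof}

\begin{lemm}\label{lem:wkb}
Let $W$ be a WKB state carried by $K$. For small $\tau$, the following hold.
\begin{enumerate}
\item If $\varphi>T$ on $K$, then $\|W\|=\OO(e^{-T\Re z})$.
\item Outside any given neighbourhood of
$K^+=\{(x,\nabla\varphi(x)):x\in K\}$, the $L^2$ norm of $\TT W$ is negligible.
\end{enumerate}
\end{lemm}

\begin{proof}
The first point follows from \eqref{eq:bZ}. For the second, since
$\TT W=\OO(h^{-C_k}(1+|\rho|)^{-k})$ for all $k$, a uniform pointwise bound is
enough. If $x$ stays away from $K$, it follows from \eqref{eq:bZ} and the
Gaussian factor in $\TT$.

Otherwise $|\nabla\varphi(x)-\xi|$ is bounded below. Let $e$ be the unit vector
in the direction of $\nabla\varphi(x)-\xi$. Deform the contour in $\TT W$ by
$y\mapsto y+i\delta k(y)e$, where $0\le k\le1$ is supported in a small ball of
fixed radius around $x$ and equals $1$ on the half ball. For small $\tau$, the
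factor $e^{-z\varphi(y)-i\xi\cdot y/h}$ gains $e^{-c\delta k(y)/h}$, and the
total loss is at most $e^{C\delta^2/h}$. Where $k\ne1$, the Gaussian is
$\OO(e^{-c/h})$. It remains to fix $\delta$ small.
\end{proof}

\subsection{Summation up to the first instanton}

For $0<|x|<r$, let $\ell(x)\in(0,\infty]$ be the integral of $H$ over the
maximal orbit through $(x,\nabla\varphi(x))$, for $\varepsilon=0$. Negative
times contribute $\varphi(x)$, and $\ell$ is lower semicontinuous. If
$\ell(x)<\infty$, the orbit has finite Agmon length. It is then bounded, so $H$
is integrable and uniformly continuous along it, and tends to $0$. Thus the
orbit is an instanton. It follows that $\ell\ge S$ everywhere.

\begin{prop}\label{prop:return}
Let $W$ be a WKB state carried by a compact set $K\not\ni0$ on which $\ell>T$,
and let $u$ be as in Lemma~\ref{lem:compare}. Then
$(u,W)=\OO(e^{-T\Re z})$ for small $\tau$.
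\end{prop}

\begin{proof}
Since $b\mapsto b_Z$ is linear, a partition of unity reduces the proof to the
case where $K$ is an arbitrarily small neighbourhood of a point $x_0$. Choose
\[
T_1<\varphi(x_0),\qquad0<T_2<\ell(x_0)-\varphi(x_0),\qquad T_1+T_2\ge T .
\]
Let $\rho_0=(x_0,-\nabla\varphi(x_0))$. By time reversal, there is $t_0$ with
$\int_{-t_0}^0H(\Phi^t\rho_0)\,dt>T_2$. So we can find
$k\in C_c^\infty((-t_0,1))$ with $k(0)>T_2$ and $k'(t)<H(\Phi^t\rho_0)$ on
$[-t_0,1]$.

The orbit of $\rho_0$ tends to the origin, hence it is not periodic. Its arc
$-t_0\le t\le1$ lies in a flow box avoiding $0$, with coordinates $(t,y)$ in
which $\XX=\partial_t$. Put $G=k(t)b(y)$, where $0\le b\le1$, $b(0)=1$, and $b$
has a sufficiently small support. Then, for some $c>0$,
\[
G\in C_c^\infty(\RM^{2n}\setminus0),\qquad\XX G\le(1-c)H,\qquad G(\rho_0)>T_2 .
\]
These properties persist for small $\varepsilon$.

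Take $\beta=0$ and $\psi=\tau G$. By \eqref{eq:taylor},
$\Re p_\psi\ge c\tau H/2$ for small $\tau$. Lemma~\ref{lem:energy} gives
$\|u\|_\psi=\OO(1)$, so the $L^2$ norm of $\TT u$ on $\{G>T_2\}$ is
$\OO(e^{-T_2\Re z})$. If $K$ is small, Lemma~\ref{lem:wkb} shows that
$\|W\|=\OO(e^{-T_1\Re z})$, and that $\TT W(x,-\xi)$ is negligible outside
$\{G>T_2\}$. We conclude by \eqref{eq:pair}.
\end{proof}

\begin{theo}\label{th:A}
Let $V_\varepsilon$ be any family of wells, consider any polyad, and let
$0<T<S$. For all sufficiently small $\varepsilon$, the Borel transform $B$
continues analytically along $[0,T]$, and \eqref{eq:main} holds as
$\hbar\to0^+$, uniformly in $\varepsilon$.
\end{theo}

\begin{proof}
Let $T<T_1<T_2<S$. By \eqref{eq:r} and Proposition~\ref{prop:return},
$(u_i,\rr_j)=\OO(e^{-T_2\Re z})$ for small $\tau$. Lemma~\ref{lem:compare} and
\eqref{eq:trunc} then give
\[
D-z\int_0^{i\sigma}e^{-zs}B(s)\,ds=\OO(e^{-T_1\Re z})
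\]
on a ray $\arg z=-\theta_0$ with $\theta_0<\pi/2$. The conjugate estimate holds
on the conjugate ray. By Lemma~\ref{lem:sector}, we may apply
Lemma~\ref{lem:borel} to $f=D$.
\end{proof}

\subsection{Exact summation}

\begin{defi}
A well is \emph{non-trapping} if the origin is the only orbit of $\XX$ in
$\{q=0\}$ which is bounded in both time directions.
\end{defi}

\begin{theo}\label{th:B}
Assume that $V_0$ is non-trapping. For each polyad there is $R>0$ such that,
for all sufficiently small $\varepsilon$, the function $B$ continues
analytically along $[0,\infty)$, is $\OO(e^{Rs})$ there, and
\[
D(\mu;\varepsilon,\hbar)=\frac1\hbar\int_0^\infty e^{-s/\hbar}
B(\mu;\varepsilon,s)\,ds\qquad\text{for }0<\hbar<1/R .
\]
\end{theo}

For imaginary $\hbar$, the eigenvalues turn into resonances at the top of the
barrier $-V$. The first two steps below adapt the approach of \cite{Sj87} to
such resonances, with an escape function built as in \cite{GS}.

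\begin{proof}
\emph{Escape function.} Let $E=x\cdot\xi$. We have
$\XX E=|\xi|^2+x\cdot\nabla V\ge cH$ near the origin and near infinity. So
$Y=\{q=0,\ \XX E\le0\}\setminus0$ is compact. Choose $R_0$ such that
$x\cdot\nabla V\ge1$ for $|x|\ge R_0$. The open sets
$\Omega_\pm=\{|x|>R_0,\ \pm E>0\}$ are invariant for $\pm t>0$.

By assumption, each point of $Y$ reaches $\Omega_+$ in the future or $\Omega_-$
in the past. Hence there are $b_\pm\ge0$ in $C_c^\infty(\{|x|<R_0\})$ such that
$\XX E+b_++b_->0$ on $Y$, and such that $\supp b_\pm$ reaches $\Omega_\pm$ in a
bounded time. Put
\[
G_1=\int_{t>0}b_+\circ\Phi^{-t}\,dt-\int_{t>0}b_-\circ\Phi^t\,dt ,
\]
where we integrate over the times for which the flow exists. In $\Omega_\pm$ we
have $\XX E\ge1$, and $\XX|x|^2=2E$ everywhere. It follows that $G_1$ is smooth
and bounded, that it vanishes near $0$, and that $E$ is proper on its support.
Also $\XX G_1=b_++b_-$.

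Let $G=k(E/R_1)G_1$, where $k\in C_c^\infty(\RM)$ equals $1$ near $0$. For
large $R_1$, the cutoff adds to $\XX G_1$ a term $\OO(1/R_1)\XX E$ supported in
$\Omega_\pm$. So $G\in C_c^\infty(\RM^{2n}\setminus0)$ and $\XX(E+G)>0$ on
$\{q=0\}\setminus0$. Taking $b\in C_c^\infty(\RM^{2n}\setminus0)$ non-negative,
and large on a sufficiently big annulus, we obtain
\begin{equation}\label{eq:escape}
\XX(E+G)+bq^2\ge cH\quad\text{on }\RM^{2n}.
\end{equation}
This inequality persists for small $\varepsilon$.

\emph{Crossing the imaginary axis.} Let $\psi=-\beta G$ and $f=1-i\beta bq$.
By \eqref{eq:taylor} and \eqref{eq:escape}, we can fix a small $\beta>0$ such
that $\Re(fp_\psi)\ge c\beta H/2$ for $|\theta-\pi/2|\le\beta^2$. Condition
\eqref{eq:range} holds for these $\theta$. We claim that, for small $h$, the
operator $L_\beta$ then has no eigenvalue on $\CC$.

Otherwise there is a sequence $h\to0$, along which $\theta$, $\varepsilon$ and
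$\mu\in\CC$ converge, with $L_\beta u=\mu u$ and $\|u\|_\psi=1$. Consider the
entire functions $h^{n/2}U(\sqrt h\,w)$. Since $\psi=0$ near $0$, their norms
in $L^2(e^{-|w|^2})$ on the balls $|w|\le c/\sqrt h$ are bounded. By
Lemma~\ref{lem:energy}, their norms on some fixed ball are bounded below. So a
subsequence converges locally uniformly to a non-zero element of the Bargmann
space. In the rescaled variable, $L_\beta$ is a differential operator whose
polynomial coefficients converge to those of $Q_{\theta-2\beta}$. The limit is
thus an eigenfunction of $Q_{\theta-2\beta}$ with eigenvalue on $\CC$, which is
impossible.

Consequently, the characteristic polynomial of $L_\beta$ on its spectral
subspace for $\CC$ is bounded and holomorphic in $z$. It equals $D$ when
$\theta<\pi/2$. With Lemma~\ref{lem:sector} and complex conjugation, this
extends $D$ to a bounded holomorphic function on a sector
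$|\arg z|\le\pi/2+\beta^2$, $|z|\ge R$.

\emph{Conclusion.} Let $B^*(s)=\frac1{2\pi i}\int D\,e^{zs}\,dz/z$, the
integral being taken upwards along the boundary of this sector. Then $B^*$ is
analytic on $(0,\infty)$, integrable at $0$, and $\OO(e^{Rs})$ at infinity. By
Cauchy's formula, its Laplace transform is $D/z$. There is no instanton, so
Theorem~\ref{th:A} applies with $T=1$. It shows that the entire function
$\int_0^1e^{z(1-s)}(B^*-B)\,ds$ is bounded for $z>0$. This function has
exponential type, is bounded for $\Re z\le0$, and tends to $0$ as
$z\to-\infty$. By the Phragm\'en-Lindel\"of principle it vanishes. Hence $B^*$
is the continuation of $B$.
\end{proof}

\begin{coro}
Let $\lambda_1(\hbar)\le\lambda_2(\hbar)\le\cdots$ be the eigenvalues of
$\hat P(\hbar)$ for a non-trapping well, and fix $j$.
\begin{enumerate}
\item Either $\lambda_{j+1}=\lambda_j$ for all small $\hbar$, or
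$\lambda_{j+1}-\lambda_j\ge\hbar^k$ for some $k$ and all small $\hbar$.
\item Any non-trapping well with the same quantum normal form has exactly the
same $\lambda_j(\hbar)$ for all small $\hbar$.
\end{enumerate}
\end{coro}

\begin{proof}
The second point follows from Theorem~\ref{th:B} and Remark~\ref{rem:BG}. For
the first, we may assume that both eigenvalues belong to one polyad. The
coefficients of $\prod_{i\ne l}(\mu-\mu_i+\mu_l)$ are polynomials in those of
$D$. Products of Borel sums are Borel sums, by convolution. So each coefficient
either vanishes identically or is equivalent to a non-zero multiple of a power
of $\hbar$. The lowest non-zero coefficient shows that the number of pairs with
$\mu_i=\mu_l$ is constant for small $\hbar$, and that the other differences are
bounded below by a power of $\hbar$.
\end{proof}

For smooth potentials the second point is false \cite{GH}. For non-trapping
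wells it shows that inverse spectral methods which pass through the normal
form, such as \cite{We}, lose no information on the low eigenvalues.

\subsection{Optimality of the threshold}

An instanton is called \emph{transverse} if the stable and unstable manifolds
of the origin meet transversally along it within $\{q=0\}$. Time reversal sends
an instanton $\gamma$ to an instanton $\bar\gamma$ with the same action. They
are distinct, because $\xi$ does not vanish on $\gamma$.

\begin{theo}\label{th:C}
Let $\varepsilon=0$ and $S<\infty$. Assume that there are exactly two
instantons $\gamma,\bar\gamma$ of action $S$, and that they are transverse.
Then, for the ground state, there is no $T>S$ such that $B$ continues
analytically along $[0,T]$ and \eqref{eq:main} holds. In particular, the ground
state energy is not the Borel sum of its perturbation series.
\end{theo}

\begin{proof}
Here $d=1$ and $N=0$. Suppose that such a $T$ exists. Below, $S'$ denotes a
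number larger than $S$ and independent of $\tau$, which may decrease from line
to line.

\emph{Step 1: passing to a ray.} The remainder in \eqref{eq:main} is bounded
and holomorphic for large $z$ in each sector $|\theta|\le\theta_0<\pi/2$. By
the Phragm\'en-Lindel\"of principle, it is
$\OO(\exp(-T|z|\sin(\theta_0-\theta)/\sin\theta_0))$ for
$0\le\theta\le\theta_0$. Taking $\theta_0$ close to $\pi/2$, we see that it is
$\OO(e^{-S'\Re z})$ on each fixed ray. Next, deform $[0,T]$ into the broken
line through $0,\,i\sigma',\,T+i\sigma',\,T$, with $\sigma'>0$ small. The
second side gives a negligible term, and the third is $\OO(|z|e^{-T\Re z})$.
By \eqref{eq:trunc}, $\mu_1-M^Z=\OO(e^{-S'\Re z})$ for small $\tau$.

\emph{Step 2: isolating the instantons.} Let $v^1,\rr^1$ be built from some
cutoff $\chi^1$, and let $u=\Pi v^1$. Choose $\delta>0$ such that $\chi^1=1$
near $\{\varphi\le4\delta\}$. The resolvent bound on $\CC$ and
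Lemma~\ref{lem:wkb} give
\begin{equation}\label{eq:uv}
\|u-v^1\|\le C\|\rr^1\|=\OO(e^{-4\delta\Re z}).
\end{equation}
Let $v,\rr$ be built from a second cutoff $\chi$, which is a non-increasing
function of $\varphi$ supported in $\{\varphi<\delta\}$. By Step~1,
\[
(u,\rr)=(\mu_1-M^Z)(u,v)=\OO(e^{-S'\Re z}).
\]
The points of $\supp\nabla\chi$ where $\ell=S$ form a compact set $K_0$, lying
on the initial arcs of $\gamma$ and $\bar\gamma$. Fix $t$ so large that
$\Phi^t$ maps $K_0^+$ into the local stable manifold over $\{\varphi<\delta\}$.
On a neighbourhood $\Omega$ of $K_0^+$, the flow exists up to time $t$ and
$\int_0^tH\circ\Phi^s\,ds>S-2\delta$.

Take $0\le b\le1$ equal to $1$ near $K_0$, with a support $K$ so thin that
$K^+\subset\Omega$. By transversality, we may also assume that the image under
$\Phi^t$ of the local unstable manifold near $K^+$ meets the local stable
manifold only along $\gamma$ and $\bar\gamma$. In \eqref{eq:r}, split
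$\nabla\chi$ and $\Delta\chi$ according to $1=b+(1-b)$, before smoothing. This
gives $\rr=\rr'+\rr''$ up to a negligible term. The state $\rr''$ is carried by
a compact set on which $\ell>S$, hence $\ell>S'$ by semicontinuity.
Proposition~\ref{prop:return} yields
\begin{equation}\label{eq:ur}
(u,e^{-tL}\rr')=e^{-t\mu_1}(u,\rr')=\OO(e^{-S'\Re z}).
\end{equation}

\emph{Step 3: damping along the instantons.} Let $k\in C_c^\infty(\Omega)$,
$0\le k\le1$, be equal to $1$ near $K^+$. For $0\le s\le t$, define a compactly
supported function $G_s$ by
\[
G_s\circ\Phi^s=k\cdot\Big(\int_0^sH\circ\Phi^{s'}ds'-S+2\delta\Big).
\]
Then $(\partial_s+\XX)G_s\le H$ and $G_t\ge0$, while $G_0=-S+2\delta$ near
$K^+$. By \eqref{eq:energy} and \eqref{eq:taylor}, for $h$ much smaller than
$\tau$,
\[
\frac{d}{ds}\|e^{-sL}\rr'\|_{\tau G_s}^2\le
C\big(1+\tau^2/h\big)\|e^{-sL}\rr'\|_{\tau G_s}^2 ,
\]
with $C$ independent of $\tau$. Gronwall's lemma and Lemma~\ref{lem:wkb} give
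$\|e^{-tL}\rr'\|=\OO(e^{-(S-3\delta)\Re z})$ for small $\tau$. Combining this
with \eqref{eq:uv} and \eqref{eq:ur}, we obtain
\begin{equation}\label{eq:J}
J(z):=(v^1,e^{-tL}\rr')=\OO(e^{-S'\Re z})\quad\text{for small }\tau .
\end{equation}
The function $J$ no longer involves the eigenfunction. For fixed $Z$, it is
holomorphic in the whole region $\Re z>0$, $Z/2<|z|<2Z$. It is bounded there,
uniformly in $Z$, because $e^{-tL}$ is a contraction.

\emph{Step 4: stationary phase on the line $\Re z=1$.} Let $z=1-i\eta$ with
$\eta\to+\infty$. With $1/\eta$ as semiclassical parameter, $L$ has symbol
$i\eta q+H+\OO(1/\eta)|\xi|^2$. By dominated convergence, $a^Z$ tends with all
its derivatives to a real function equal to $1$ at the origin, which is
positive if $r$ was chosen small. Also $b_Z\to b$ in $C^\infty$ for every
cutoff $b$. Thus $\rr'$ and $\overline{v^1}$ are Lagrangian states on the local
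unstable and stable manifolds. Their principal amplitudes are positive
multiples of $b\,\nabla\chi\cdot\nabla\varphi\le0$ and of $\chi^1$.

We now use the standard calculus of Lagrangian states \cite{Du}. Since
$e^{-sL}$ is a contraction, the WKB parametrix represents $e^{-tL}\rr'$ up to
$\OO(\eta^{-\infty})$. It is a Lagrangian state on the unstable manifold, whose
principal symbol is transported by $\Phi^t$ and multiplied by the positive
factor $\exp(-\int H)$. In the integral $J$, the two Lagrangian manifolds meet
cleanly along arcs of $\gamma$ and $\bar\gamma$, where $\chi^1=1$ and the phase
equals $S$. Stationary phase in the $n-1$ transverse directions gives
\begin{equation}\label{eq:sp}
e^{zS}J(z)=\eta^{-(n-1)/2}\big(A_\gamma+A_{\bar\gamma}+o(1)\big),
\end{equation}
where each of $A_\gamma$, $A_{\bar\gamma}$ is a negative number times an eighth
root of unity.

The two roots of unity are equal. Indeed, choose a point of the initial arc of
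$\gamma$ and a point of its final arc, separated by a time $t'$, and let
$b_1,b_2\ge0$ be small bump functions at their projections. The root attached
to $\gamma$ is the phase of the leading coefficient of
$e^{zS}(b_2e^{-z\varphi},e^{-t'L}b_1e^{-z\varphi})$. By continuity it does not
depend on the two points. Exchanging $b_1$ and $b_2$ replaces $\gamma$ by
$\bar\gamma$, and it does not change the expression, since $e^{-t'L}$ is
symmetric. Hence $A_\gamma+A_{\bar\gamma}\ne0$.

\emph{Step 5: contradiction.} Consider
\[
I(Z)=\int e^{zS+(z+iZ)^2/Z}J(z)\,dz
\]
over the segment $\Re z=1$, $|\Im z+Z|\le Z/4$. By \eqref{eq:sp},
$|I(Z)|\sim cZ^{1-n/2}$ with $c>0$. Now push the segment horizontally onto the
ray $\cos\theta=\tau$, where $\tau$ is small and fixed. On the two horizontal
sides, the integrand is $\OO(e^{(C\tau-1/16)Z})$. On the ray we have
$\tau Z/2\le\Re z\le2\tau Z$, and by \eqref{eq:J} the integrand is
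$\OO(e^{-(S'-S-2\tau)\Re z})$. So $I(Z)$ is exponentially small, a
contradiction.
\end{proof}

\begin{rema}
Two cases are left open. For a trapping well without instantons,
Theorem~\ref{th:A} holds for every $T$, but we have not proved that the
integral converges for $T=\infty$. When the shortest instantons are degenerate
or more numerous, we have not excluded cancellations between them.
\end{rema}

\section{Examples}\label{sec:ex}

\subsection{The near Fermi resonance}

Every one-dimensional well is non-trapping, whatever the number of its local
minima, because $\dot x=\pm\sqrt{2V}$ on $\{q=0\}$. The same is true of a sum
$\sum V_j(x_j)$ of such wells of equal degree: either one of the partial
energies is positive, or they all vanish. By \eqref{eq:escape}, the property
survives small couplings.

In any dimension, a well is non-trapping as soon as
\begin{equation}\label{eq:virial}
2V+x\cdot\nabla V>0\quad\text{for }x\ne0 ,
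\end{equation}
since $x\cdot\xi$ then increases strictly along the non-constant orbits in
$\{q=0\}$. This covers all convex wells. It also covers the family
\[
V_\varepsilon=(\tfrac12+\varepsilon)x_1^2+(2+2c\varepsilon)x_2^2+x_1^3
+\tfrac12x_1x_2^2+\gamma x_1^2x_2+x_1^4+x_2^4 ,
\]
whose polyads are approximated at order $3$ in \cite[Section~5]{BGV} for
$\gamma=0$ and $\gamma=1$.

\begin{prop}
Let $\gamma^2\le3$. For each polyad and all small $\varepsilon$ and $\hbar$,
the eigenvalues of $\hbar^{-1}\hat P_\varepsilon$ in the polyad are exactly the
roots of the Borel sum of $\sum D_k(\mu;\varepsilon)\hbar^k$.
\end{prop}

\begin{proof}
The $V_\varepsilon$ are wells for small $\varepsilon$ by
\cite[Proposition~5.1]{BGV}. For $\varepsilon=0$, the left side of
\eqref{eq:virial} is
\begin{multline*}
2x_1^2+5x_1^3+6x_1^4+\big(6x_2^4+\tfrac52x_1x_2^2\big)
+\big(8x_2^2+5\gamma x_1^2x_2\big)\\
\ge x_1^2\Big(2-\tfrac{25}{96}+5x_1+\big(6-\tfrac{25}{32}\gamma^2\big)x_1^2\Big).
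\end{multline*}
The last factor is positive, because
$4\cdot\frac{167}{96}\cdot\frac{117}{32}>25$. For $x_1=0$, the inequality
\eqref{eq:virial} is clear. So Theorem~\ref{th:B} applies.
\end{proof}

\subsection{A well with an instanton}

\begin{prop}
There are wells on $\RM^2$ which satisfy the assumptions of
Theorem~\ref{th:C}.
\end{prop}

\begin{proof}
Let $\zeta=x_1+ix_2$, and consider first $V_*=|\zeta|^2/(2|1-\zeta|^2)$ on
$\CM\setminus\{1\}$. Its Agmon metric is complete and equal to $|dF|^2$, where
$F=\zeta+\log(1-\zeta)$. Along an instanton, $F$ describes a straight segment
from $0$ to a point of $2\pi i\mathbb Z$, so that $|(1-\zeta)e^\zeta|=1$. This
is Szeg\H{o}'s curve, which consists of one loop around $1$ and two unbounded
branches, all issued from $0$. Hence $V_*$ has a single pair of instantons, of
action $2\pi$. Along the positively oriented loop, the unstable and stable
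manifolds are the graphs of $d|F|$ and $-d|2\pi i-F|$. They are transverse,
since $|F|+|2\pi i-F|$ has a non-degenerate minimum across the segment.

Let $K$ be the closed Agmon ball of radius $3\pi$, and let $Q$ be a real
polynomial which is $C^3$ close to $(\sqrt2\,|1-\zeta|)^{-1}$ near $K$. For
$k>\deg Q$ and small $\eta>0$, the polynomial
\[
V=|x|^2\big(Q^2+\eta(1+|x|^2)^k\big)
\]
is a well which is $C^3$ close to $V_*$ near $K$. The transverse pair persists,
with action close to $2\pi$.

It remains to exclude other instantons of action at most $3\pi$. Such orbits
stay in $K$. As $V\to V_*$, a subsequence of them, normalized on the local
unstable manifold, converges to an orbit of finite action, hence to the loop.
Having followed the loop, these orbits cannot leave a fixed small neighbourhood
of the origin again, since their exit points would accumulate on an instanton
of $V_*$ of action at most $\pi$. So they lie on the local stable manifold
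after a fixed time. By transversality, they belong to the pair already found.
\end{proof}

\end{document}
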